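\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\covol}{\operatorname{covol}}

\title[Local mixing at a single denominator]{Local mixing at a single denominator and the residual distribution of modular symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

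\begin{abstract}
We prove a local limit theorem for additive functions of the continued fraction of $a/q$, with $q$ fixed, for all but $O(X^{1/2+\epsilon})$ denominators $q\le X$, and we show that the exponent $1/2$ is best possible. Outside a set of this size, we deduce the Mazur--Rubin conjecture on modular symbols modulo $\ell$, and local limit theorems for modular symbols, Euclid's algorithm and Dedekind sums.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and main results}
For $q\ge2$, let $\PP_q$ be the uniform probability on the $\varphi(q)$ reduced fractions $a/q\in(0,1)$, and let $\EE_q$ be its expectation. Let $E/\Q$ be an elliptic curve of conductor $N$ with newform $f_E$. Its modular symbols are
\[
[r]^\pm=\frac{\pi i}{\Omega^\pm}\left(\int_{i\infty}^{r}f_E(z)\,dz\pm\int_{i\infty}^{-r}f_E(z)\,dz\right),\qquad r\in\Q.
\]
Given a prime $\ell$, we normalize the periods $\Omega^\pm$ so that these numbers are $\ell$-integral rationals, not all divisible by $\ell$. For a good ordinary prime $\ell$ with $E[\ell]$ irreducible, Mazur and Rubin conjectured that $[a/q]^\pm$ equidistributes modulo $\ell$ under $\PP_q$ as $q\to\infty$. See \cite{LeS,CN} for the conjecture and \cite{MR} for its context.

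Geometrically, one lifts the geodesic from $\infty$ to $a/q$ to a finite abelian cover of $X_0(N)$ and asks on which sheet it ends. For a $\Z^d$-cover, the same question asks for a local limit theorem. For the Haar measure in place of $\PP_q$, the answer is the \emph{local mixing} theorem of Oh--Pan \cite{OP} and Pan \cite{Pa}: a given sheet has mass of order $t^{-(p+h/2)}$ at time $t$, where $p$ counts the Cauchy directions and $h$ the Gaussian ones.

Much is known after averaging over all $q\le X$. Petridis and Risager \cite{PR} proved a Gaussian law for modular symbols. Lee and Sun \cite{LeS} and Constantinescu and Nordentoft \cite{CN} proved the averaged conjecture, and \cite{CN} also treats single denominators in some cases with Eisenstein congruences. The Gaussian law was recently extended to the average over squarefree $q$ \cite{Sq}. Averaged limit laws for continued fractions are proved in \cite{He,BV,Va,BD}. For a single $q$ one has the variance of modular symbols at prime $q$ \cite{B+}, tail bounds for partial quotients \cite{ABH}, and the recent work on Zaremba's conjecture \cite{Sh,Zh}. As far as we know, the conjecture was open for almost all $q$, and even on average over prime $q$.

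\begin{thm}\label{MR}
Let $\ell$ be an odd prime with $E[\ell]$ irreducible, and let $n\ge1$. For every $\epsilon>0$ there is $\delta>0$ such that, for all but $O(X^{1/2+\epsilon})$ integers $q\le X$,
\[
\PP_q\big([a/q]^\pm\equiv b \bmod \ell^n\big)=\ell^{-n}+O(q^{-\delta})\qquad\text{for all }b.
\]
\end{thm}

In particular the conjecture holds along almost all primes. We do not prove it for every $q$. Theorem \ref{MR} is a case of a general theorem, and for that theorem the exponent $1/2$ is optimal.

To state it, let $U=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\cA=\{U^kT^l:k,l\ge1\}$. Each reduced $a/q\in[0,1)$ has a unique continued fraction of even length, $[0;k_1,l_1,\dots,k_n,l_n]$. We identify $a/q$ with the word
\[
\gamma=U^{k_1}T^{l_1}\cdots U^{k_n}T^{l_n}=\begin{pmatrix}*&a\\ b&q\end{pmatrix}
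\]
in the free monoid $\cG\subset\SL_2(\Z)$ on the alphabet $\cA$, and write $q=q(\gamma)$. Put $G_N=\SL_2(\Z/N\Z)$. A \emph{cost of level $N$} is a function
\[
W(\alpha_1\cdots\alpha_n)=\sum_{j=1}^n f(\alpha_1\cdots\alpha_{j-1},\alpha_j),\qquad f:G_N\times\cA\to\R^d .
\]
No growth condition is imposed on $f$. Consider the following hypotheses.
\begin{enumerate}
\item[(H1)] There is a lattice $\Lambda\subset\R^d$ such that, for every multiple $r$ of $N$, the values $W(\gamma)$ with $\gamma\equiv1\bmod r$ generate $\Lambda$.
\item[(H2)] For some decomposition $d=p+h$ and some $A_t\in\R^d$, the following holds with $B_t=\operatorname{diag}(tI_p,\sqrt t\,I_h)$. If $\gamma$ is uniform in $\{q(\gamma)\le e^t\}$, then $B_t^{-1}(W(\gamma)-A_t)$ converges as $t\to\infty$ to a law with a continuous density $\mathsf F$.
\end{enumerate}
Under (H1), the values of $W$ on the class $\gamma\equiv g\bmod N$ lie in a single coset $\Lambda_g$ of $\Lambda$. Indeed, appending a word congruent to $g^{-1}$ changes all these values by the same amount.

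For $g\in G_N$ and $\cB\subset\cA$, let $\cG(g,\cB)$ be the set of words $\gamma\equiv g\bmod N$ whose last letter is in $\cB$. Let $\omega_q$ be the uniform probability on the elements of $G_N$ with lower right entry $q$, and put
\begin{equation}\label{const}
\mathsf c_q=\omega_q(g)\,\varpi(\cB),\qquad \varpi(\cB)=\sum_{U^kT^l\in\cB}\frac1{(kl+1)(kl+l+1)} .
\end{equation}
Note that $\varpi(\cA)=1$.

\begin{thm}\label{main}
Let $W$ satisfy {\rm(H1)}, and fix $g$ and $\cB$.
\begin{enumerate}
\item Let $\Lambda'\subset\Lambda$ have finite index. For every $\epsilon>0$ there is $\delta>0$ such that, for all but $O(X^{1/2+\epsilon})$ integers $q\le X$ and all $\xi\in\Lambda_g$,
\[
\PP_q\big(\gamma\in\cG(g,\cB),\ W(\gamma)\in\xi+\Lambda'\big)=\frac{\mathsf c_q}{[\Lambda:\Lambda']}+O(q^{-\delta}).
\]
\item Assume also {\rm(H2)}. There is a set $\mathcal E$ of integers, with $\#(\mathcal E\cap[1,X])\ll_\epsilon X^{1/2+\epsilon}$ for all $\epsilon>0$, such that as $q=e^t\to\infty$ outside $\mathcal E$,
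\[
t^{p+h/2}\,\PP_q\big(\gamma\in\cG(g,\cB),\ W(\gamma)=\xi\big)=\mathsf c_q\covol(\Lambda)\,\mathsf F\big(B_t^{-1}(\xi-A_t)\big)+o(1),
\]
uniformly in $\xi\in\Lambda_g$.
\end{enumerate}
\end{thm}

We call a set $\mathcal E$ of the size in (2) \emph{sparse}.

\begin{exmp}\label{Ded}
Let $R(\gamma)=\sum_j(k_j-l_j)$. By the Barkan--Hickerson formula \cite{Hi}, the Dedekind sum satisfies
\begin{equation}\label{BH}
12\,s(a,q)=R(\gamma)+(a-b)/q .
\end{equation}
Vardi \cite{Va} proved that $2\pi s(a,q)/\log q$ tends to the standard Cauchy law on average over $q$. So (H2) holds with $p=1$, $h=0$, $A_t=0$ and $\mathsf F(x)=6/(\pi^2x^2+36)$. Modulo $12$, $R$ is the abelianization map of $\SL_2(\Z)$, which factors through $G_{12}$. On the free group $\langle U,T\rangle$, the homomorphism $R$ takes the value $12$ at the relator $(UT^{-1})^6$. By Lemma \ref{gen} below, (H1) holds with $\Lambda=12\Z$ whenever $12\mid N$.
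\end{exmp}

\subsection{Modular symbols}
Suppose $X_0(N)$ has genus $\mathsf g\ge1$, and let $H=H_1(X_0(N),\R)$. For cusps $r,r'$, let $\{r,r'\}\in H$ be the class defined by integrating cusp forms from $r$ to $r'$. The map $\gamma\mapsto\{0,\gamma0\}$ is a homomorphism on $\Gamma_0(N)$ that kills parabolic elements. The image $\Lambda$ of $\Gamma_1(N)$ is a lattice in $H$. If $(q,N)=1$, all cusps with denominator congruent to $q$ modulo $N$ are $\Gamma_1(N)$-equivalent. So the classes $\{0,a/q\}$ lie in one coset $\Lambda(q)$ of $\Lambda$.

Let $\mathsf F$ be the centered Gaussian density on $H$ under which $\xi\mapsto\operatorname{Re}\int_\xi f(z)dz$ has variance $4\|f\|^2/\operatorname{vol}(\Gamma_0(N)\backslash\mathbb H^2)$ for every $f\in S_2(\Gamma_0(N))$. Here $\|f\|^2=\int|f|^2dx\,dy$.

\begin{thm}\label{hom}
As $q\to\infty$ through integers prime to $N$ and outside a sparse set,
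\[
(\log q)^{\mathsf g}\,\PP_q\big(\{0,a/q\}=\xi\big)=\covol(\Lambda)\,\mathsf F\big(\xi/\sqrt{\log q}\big)+o(1),
\]
uniformly in $\xi\in\Lambda(q)$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{hom} and \ref{MR}]
The class $\{g0,g\alpha0\}$ depends only on $\alpha$ and $g\bmod N$. Hence $W(\gamma)=\{0,\gamma0\}=\{0,a/q\}$ is a cost of level $N$.

Let $N\mid r$. By Lemma \ref{gen}, the values in (H1) generate the image of $\Gamma(r)$. This image is $\Lambda$, because the parabolic elements $T$ and $U^N$ generate $\Gamma_1(N)$ modulo $r$. It suffices to check this modulo prime powers. At a prime not dividing $N$ they generate $\SL_2$. At a prime dividing $N$, factor a matrix into lower unipotent, diagonal and upper unipotent parts, and note that the diagonal part of $T^xU^N$ has first entry $1+Nx$.

Petridis and Risager \cite{PR} prove, for each $f\in S_2(\Gamma_0(N))$ and each class of cusps, that $\operatorname{Re}\int_{i\infty}^{a/q}f(z)dz/\sqrt{\log q}$ is asymptotically Gaussian on average over $q$, with the variance above. By the Cram\'er--Wold device, (H2) holds with $p=0$ and $h=2\mathsf g$. Theorem \ref{hom} follows by taking $\cB=\cA$ in Theorem \ref{main}(2) and summing over $g$.

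The cost $[a/q]^\pm-[0]^\pm$ is a linear image of $W$. Let $\Lambda^\pm\subset\Z_{(\ell)}$ be the image of $\Lambda$, which is a cyclic group. As $E[\ell]$ is odd and irreducible, Chebotarev's theorem gives a prime $l\equiv1\bmod N$ with $a_l(E)\not\equiv l+1\bmod\ell$. For $r\in\Q$, the cusps $lr$ and $(r+j)/l$ are $\Gamma_1(N)$-equivalent to $r$. So the Hecke relation
\[
a_l(E)[r]^\pm=[lr]^\pm+\sum_{j=0}^{l-1}[(r+j)/l]^\pm
\]
shows that $(a_l(E)-l-1)[r]^\pm\in\Lambda^\pm$. Thus $\Lambda^\pm$ is generated by an $\ell$-adic unit, and (H1) holds with this lattice. Apply Theorem \ref{main}(1) with $\Lambda'=\ell^n\Lambda^\pm$ and $\cB=\cA$, and sum over $g$.
\end{proof}

\subsection{Euclid's algorithm and Dedekind sums}
Let $\operatorname{len}(a/q)$ be the number of divisions in Euclid's algorithm. On average over $q\le e^t$ it is asymptotically Gaussian, with mean $\mu t$, where $\mu=12\log2/\pi^2$, and variance $\varsigma^2t$, where $\varsigma>0$ \cite{He,BV}.

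\begin{thm}
As $q=e^t\to\infty$ outside a sparse set, uniformly in $\xi\in\Z$,
\[
\sqrt t\;\PP_q(\operatorname{len}=\xi)=\frac{e^{-(\xi-\mu t)^2/(2\varsigma^2t)}}{\varsigma\sqrt{2\pi}}+o(1),\qquad
t\;\PP_q(R=\xi)=\frac{6}{\pi^2(\xi/t)^2+36}+o(1).
\]
\end{thm}

\begin{proof}
Take $N=1$ and $f\equiv2$. The letters $U^rT^r$ show that (H1) holds with $\Lambda=2\Z$. We have $\operatorname{len}=W-1$ if $l_n=1$, and $\operatorname{len}=W$ otherwise. Each of these two sets of last letters has $\varpi=1/2$, which gives the first formula. For the second, use Example \ref{Ded} with $N=12$. Since $\omega_q$ is invariant under left multiplication by $T$, each coset of $12\Z$ has weight $1/12$.
\end{proof}

\subsection{The exponent in the main theorem}\label{sharp}
The exponent $1/2$ cannot be lowered in either part of Theorem \ref{main}. Take $W=R$, $N=24$, $g=1$ and $\cB=\cA$. For odd $q$, Dedekind's congruence \cite{RG} reads
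\[
12q\,s(a,q)\equiv q+1-2\left(\frac aq\right)\pmod 8 .
\]
Let $q$ be a square prime to $6$. Then $q\equiv1\bmod24$, so $\mathsf c_q$ is a positive constant, and the Jacobi symbol is always $1$. By \eqref{BH}, $R(\gamma)\equiv b-a\equiv0\bmod8$ on $\cG(1,\cA)$. So $R$ omits the class $12+24\Z$, and all large squares prime to $6$ are exceptional. This is a reciprocity obstruction of the kind studied by Rickards and Stange \cite{RS}.

\subsection{About the proof of Theorem \ref{main}}
The framework is that of Pan \cite{Pa}, which builds on Guivarc'h--Hardy \cite{GH} and Ledrappier--Sarig \cite{LS}. One codes the geodesics with a countable alphabet and applies Fourier inversion on the dual of the deck group. The result is a two-parameter family of twisted transfer operators with a single singular point, and the shape of the singularity gives the exponent $p+h/2$. We read that shape off from (H2), in the spirit of Aaronson--Denker \cite{AD}.

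These operators only see averages over many denominators. Our new ingredient, Proposition \ref{disp}, removes the average. Cutting a word in two writes its denominator as a scalar product $x\cdot y$, as in the work of Bourgain and Kontorovich \cite{BK}. We cut at $|y|\approx X^{1/4}$ and apply the Cauchy--Schwarz inequality in $x$, which produces congruences to moduli up to about $X^{1/2}$. The large sieve handles the largest moduli. For the others we insert a short free block of letters at the cut, and twist its transfer operator by a congruence representation as well. Uniform bounds for congruence twists of this type were introduced in \cite{BGS,OW,MOW}, the last two using Dolgopyat's method \cite{Do}. We prove the version that we need.

\subsection{On the remaining denominators}
We expect that Theorems \ref{MR} and \ref{hom} hold without an exceptional set. By Section \ref{sharp}, a proof would have to use more about modular symbols than (H1) and (H2).

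\section{Preparations: continued fractions and twisted operators}

\subsection{Symbolic model for the rationals}
For $\gamma\in\cG$, let $x(\gamma)=(b,q)$ be the bottom row and $y(\gamma)=(a,q)^{\mathsf T}$ the right column. Both are primitive, and $0\le a,b<q$. Transposition preserves $\cG$ and reverses the digits, so each of these vectors determines $\gamma$. At most $Q^2$ words have $q(\gamma)\le Q$, and
\begin{equation}\label{prod}
q(\gamma_1\gamma_2)=x(\gamma_1)\cdot y(\gamma_2),\qquad q(\gamma_1)q(\gamma_2)\le q(\gamma_1\gamma_2)\le2q(\gamma_1)q(\gamma_2).
\end{equation}
In particular $q(\gamma)\ge2^n$ on $\cA^n$. Also $\sum_{\alpha\in\cA}q(\alpha)^{-3/2}\le\zeta(3/2)^2<7$.

A word acts on $[0,1]$ as a M\"obius map, with derivative $\gamma'(z)=(bz+q)^{-2}$. The interval $J(\gamma)=\gamma^{\mathsf T}[0,1)$ has left endpoint $b/q$ and length between $q^{-2}/2$ and $q^{-2}$. A word $\gamma$ has the suffix $\gamma_2$ if and only if $b/q\in J(\gamma_2)$. Two such intervals are disjoint unless one word is a suffix of the other.

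\begin{lem}\label{gen}
Regard $\cG$ as a submonoid of the free group on $U,T$. For every $r$, it maps onto $G_r$, and its elements congruent to $1$ generate the kernel of the map from the free group to $G_r$.
\end{lem}

\begin{proof}
The letters $UT$, $UT^2$, $U^2T$ generate the free group, and a submonoid of a finite group is a subgroup. So $\cG$ maps onto $G_r$, and we may choose a transversal of the kernel inside $\cG$. The kernel is generated by the Schreier elements $\gamma_1\alpha\gamma_2^{-1}$, with $\gamma_1,\gamma_2$ in the transversal, $\alpha\in\cA$ and $\gamma_1\alpha\equiv\gamma_2$. If $\gamma_3\in\cG$ satisfies $\gamma_2\gamma_3\equiv1$, such an element equals $(\gamma_1\alpha\gamma_3)(\gamma_2\gamma_3)^{-1}$.
\end{proof}

\subsection{The transfer operator with unitary twists}
A \emph{representation} of $\cG$ is a homomorphism $\rho$ to the unitary group of a Hilbert space. It may be prescribed arbitrarily on $\cA$. On Lipschitz functions from $[0,1]$ to that space, with norm $\|\Phi\|_\infty+\Lip\Phi$, define
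\[
L_{s,\rho}\Phi(z)=\sum_{\alpha\in\cA}\alpha'(z)^s\rho(\alpha)^{-1}\Phi(\alpha z),\qquad\text{so that}\qquad
L^n_{s,\rho}\Phi(z)=\sum_{\gamma\in\cA^n}\gamma'(z)^s\rho(\gamma)^{-1}\Phi(\gamma z).
\]
This family is holomorphic for $\operatorname{Re}s>1/2$. The scalar operator $L_1$ is the square of the Gauss--Kuzmin operator. It preserves integrals and fixes $\psi(z)=1/((1+z)\log2)$. There is $c>0$ such that
\begin{equation}\label{GK}
L_1^n\Phi=\psi\int_0^1\Phi+O(e^{-cn}\|\Phi\|);
\end{equation}
see \cite[Chapter 2]{IK}.

Let $\operatorname{Re}s\ge3/4$ and $a_n=\sum_{\gamma\in\cA^n}q(\gamma)^{-2\operatorname{Re}s}$. Then $a_n\le7^n$, and $a_n\le2\cdot4^{n(1-\operatorname{Re}s)}$ if $\operatorname{Re}s\ge1$. Termwise estimation gives, for every $\rho$,
\begin{equation}\label{LY}
\|L_{s,\rho}^n\Phi\|_\infty\le a_n\|\Phi\|_\infty,\qquad
\Lip(L_{s,\rho}^n\Phi)\le a_n\big(2|s|\,\|\Phi\|_\infty+4^{-n}\Lip\Phi\big).
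\end{equation}

\begin{lem}\label{high}
There are absolute constants $t_0,\delta_0,c,C>0$ such that the following hold for every representation $\rho$.
\begin{enumerate}
\item If $|\operatorname{Re}s-1|\le\delta_0$ and $|\operatorname{Im}s|\ge t_0$, then $\|L^n_{s,\rho}\|\ll|s|^Ce^{-cn}$ for all $n$.
\item If $L_{1+it,\rho}\Phi=\zeta\Phi$ with $|\zeta|=1$ and $\Phi\ne0$, then $t=0$ and $\Phi=\psi v$, where $\rho(\alpha)^{-1}v=\zeta v$ for all $\alpha\in\cA$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $|t|$ be large and put $\|\Phi\|_t=\|\Phi\|_\infty+|t|^{-1}\Lip\Phi$. Let $L=L_{1+it',\rho}$ with $|t'-t|\le1$, let $m=\lceil\log|t|\rceil$, and suppose $\|\Phi\|_t\le1$.

Expand $\int_0^1|L^m\Phi|^2$ as a sum over $\gamma_1,\gamma_2\in\cA^m$. Write $q_j=q(\gamma_j)$ and $\vartheta_j=b(\gamma_j)/q_j$. Each term is an oscillatory integral. Its amplitude has Lipschitz norm $O(q_1^{-2}q_2^{-2})$, and its phase has derivative
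\[
-\frac{2t'(\vartheta_1-\vartheta_2)}{(1+\vartheta_1z)(1+\vartheta_2z)} .
\]
If $|\vartheta_1-\vartheta_2|>|t|^{-1/2}$, integration by parts bounds the term by $O(|t|^{-1/2}q_1^{-2}q_2^{-2})$. For fixed $\gamma_1$, the remaining $\gamma_2$ satisfy $\sum q_2^{-2}\ll|t|^{-1/2}$, because the intervals $J(\gamma_2)$ are disjoint and have length at most $4^{-m}$. Hence $\int|L^m\Phi|\ll|t|^{-1/4}$.

By \eqref{LY}, $|L^m\Phi|$ has Lipschitz norm $O(|t|)$. So for a suitable $m'\asymp\log|t|$, \eqref{GK} gives
\[
|L^{m+m'}\Phi|\le L_1^{m'}|L^m\Phi|\ll|t|^{-1/4}.
\]
With $n_0=2m+m'$, one more use of \eqref{LY} gives $\|L^{n_0}\|_t\ll|t|^{-1/4}$.

The function $\log\|L^{n_0}_{s,\rho}\|_t$ is subharmonic on the disc $|s-1-it|\le1/4$. It is at most $O(\log|t|)$ there by \eqref{LY}, and at most $-\frac14\log|t|+O(1)$ on the vertical diameter. The two-constants theorem, applied in each half disc, gives $\|L^{n_0}_{s,\rho}\|_t\le|t|^{-1/8}$ for $|s-1-it|\le\delta_0$ and $|t|\ge t_0$. Iterating this bound proves (1).

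(2) We have $|\Phi|\le L_1|\Phi|$, and both sides have the same integral. So equality holds, and $|\Phi|$ is a positive multiple of $\psi$. Put $u=\Phi/|\Phi|$. Equality in the triangle inequality gives
\[
\alpha'(z)^{it}\rho(\alpha)^{-1}u(\alpha z)=\zeta u(z)\qquad\text{for all }\alpha,z .
\]
Thus $\psi u^{\otimes k}$ is an eigenfunction of $L_{1+ikt,\rho^{\otimes k}}$ with eigenvalue $\zeta^k$, for every $k$. By (1), $t=0$. Now $|u(z)-u(z')|=|u(\gamma z)-u(\gamma z')|$ for all $\gamma\in\cG$, so $u$ is constant.
\end{proof}

A \emph{congruence representation} is a unitary representation of $\SL_2(\Z)$ that factors through some $G_r$. Selberg's theorem \cite{Se} implies property $(\tau)$ \cite[Chapter 4]{Lu}. That is, given a finite generating set, there is $c>0$ such that in every congruence representation without invariant vectors, each unit vector is moved at least $c$ by some generator.

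\begin{lem}\label{gap}
For every $D$ there are $r_0\ge1$ and $c>0$ with the following property. Let $\sigma$ be a representation of $\cG$ on $\C^D$, and let $\pi$ be an irreducible congruence representation that is nontrivial on $\Gamma(r_0)$. Then
\[
\|L^n_{1+it,\sigma\otimes\pi}\|\ll_D(1+|t|)^Ce^{-cn}\qquad(t\in\R,\ n\ge0).
\]
\end{lem}

\begin{proof}
We first choose $r_0$ so that the hypothesis forces $\dim\pi>D$. In $G_r$, the element $T$ is conjugate to $T^{j^2}$ for every unit $j$. So if $\pi(T)$ has an eigenvalue of order $m$, then $\dim\pi$ is at least the number of squares in $(\Z/m\Z)^\times$, which tends to infinity with $m$. Hence $\dim\pi\le D$ implies $\pi(T^{m_0})=1$ for some $m_0=m_0(D)$. By Wohlfahrt's theorem \cite{Wo}, a normal congruence subgroup containing $T^{m_0}$ contains $\Gamma(2m_0)$. Take $r_0=2m_0$.

By Lemma \ref{high}(1), we may assume $|t|\le t_0$. It suffices to show that the operators $\zeta-L_{1+it,\sigma\otimes\pi}$ with $|\zeta|=1$ are uniformly bounded below. Indeed, the spectral radius is at most $1$, and boundary points of the spectrum are approximate eigenvalues. So the resolvents are then uniformly bounded outside a fixed circle of radius less than $1$, and Cauchy's formula gives the lemma.

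Suppose instead that $\|\Phi_j\|=1$ and $\|(\zeta_j-L_{1+it_j,\sigma_j\otimes\pi_j})\Phi_j\|\to0$. By \eqref{LY} with $n=1$, the norms $\|\Phi_j\|_\infty$ are bounded below. Take an ultraproduct of the representations $\sigma_j\otimes\pi_j$. The $\Phi_j$ are equicontinuous, so they define a nonzero Lipschitz function with values in it. The series defining the operators converge uniformly in $j$, so this function is an eigenfunction as in Lemma \ref{high}(2). Along a subsequence we therefore get unit vectors $v_j$ and a scalar $\zeta$ of modulus $1$ such that $(\sigma_j\otimes\pi_j)(\alpha)^{-1}v_j-\zeta v_j\to0$ for every $\alpha$.

Let $Q_j$ be the partial trace over $\C^D$ of the projection onto $v_j$. It is a positive operator on the space of $\pi_j$, of trace $1$ and rank at most $D$. In Hilbert--Schmidt norm,
\[
\|\pi_j(\alpha)Q_j\pi_j(\alpha)^{-1}-Q_j\|\to0,\qquad
\Big\|Q_j-\frac{I}{\dim\pi_j}\Big\|^2\ge\frac1D-\frac1{D+1}.
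\]
By Schur's lemma, the operators of trace zero form a congruence representation without invariant vectors. This contradicts $(\tau)$.
\end{proof}

\section{Local mixing at a single denominator}

\subsection{Asymptotic analysis on average}
Let $W$ satisfy (H1). Fix a closed fundamental parallelepiped $\Theta$ for $2\pi\Lambda^*$, centered at $0$, where $\Lambda^*$ is the dual lattice. For a multiple $r$ of $N$, define a representation of $\cG$ on $\ell^2(G_r)$ by
\begin{equation}\label{sigma}
(\sigma_\theta(\alpha)v)(g)=e^{i\langle\theta,f(g,\alpha)\rangle}v(g\alpha).\quad\text{Then}\quad(\sigma_\theta(\gamma)v)(1)=e^{i\langle\theta,W(\gamma)\rangle}v(\gamma).
\end{equation}
Write $\one_\cB(\gamma)$ for the indicator that the last letter of $\gamma$ lies in $\cB$, and $\bar v$ for the mean of $v$.

\begin{prop}\label{avg}
Fix a multiple $r$ of $N$. There are $\delta_1>0$, a compact neighborhood $\mathcal U\subset\Theta$ of $0$, and a continuous function $s:\mathcal U\to\C\setminus\{0\}$, with $s(0)=1$ and $\operatorname{Re}s(\theta)<1$ for $\theta\ne0$, such that for all $v:G_r\to\R$ and $\cB\subset\cA$,
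\[
\sum_{q(\gamma)\le X}e^{i\langle\theta,W(\gamma)\rangle}v(\gamma)\one_\cB(\gamma)=\one_{\mathcal U}(\theta)\,\varrho(\theta,v,\cB)\frac{X^{2s(\theta)}}{s(\theta)}+O(X^{2-\delta_1})
\]
uniformly in $\theta\in\Theta$. Here $\varrho$ is continuous in $\theta$, and $\varrho(0,v,\cB)=\varrho_0\,\bar v\,\varpi(\cB)$ with $\varrho_0>0$.
\end{prop}

\begin{proof}
Let $L=L_{s,\sigma_{-\theta}}$, and let $L^\cB$ be the same operator with the sum restricted to $\cB$. By \eqref{sigma}, for $\operatorname{Re}s>1$,
\[
\sum_\gamma e^{i\langle\theta,W(\gamma)\rangle}v(\gamma)\one_\cB(\gamma)\,q(\gamma)^{-2s}=\big\langle\big(L^\cB(1-L)^{-1}\one_{\{1\}}\big)(0),v\big\rangle .
\]
By dominated convergence, $L$ is norm continuous in $(s,\theta)$. For $\operatorname{Re}s>1$ its spectral radius is less than $1$. For $\operatorname{Re}s=1$ it is power bounded, and its essential spectral radius is at most $1/4$, by \eqref{LY} and Hennion's theorem \cite{Hen}.

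Suppose $\operatorname{Re}s=1$ and $1$ is an eigenvalue. By Lemma \ref{high}(2), $s=1$ and $\sigma_{-\theta}$ has an invariant vector. This vector has constant modulus, since $\cG$ maps onto $G_r$. Then \eqref{sigma} and (H1) force $\theta=0$, and the vector is constant. So the only singular point with $\operatorname{Re}s\ge1$ is $(s,\theta)=(1,0)$. There the eigenvalue is simple, and its spectral projection sends $\one_{\{1\}}$ to $\psi\one_{G_r}/|G_r|$.

Let $\lambda(s,\theta)$ be the nearby eigenvalue. It is continuous, and holomorphic in $s$. For real $s>1$ near $1$, the number $\lambda(s,0)$ is real and at most $4^{1-s}$, so $\partial_s\lambda(1,0)<0$. By Rouch\'e's theorem, for small $\theta$ the equation $\lambda(s,\theta)=1$ has a unique root $s(\theta)$ near $1$, which is simple and continuous in $\theta$. Let $\varrho$ be the residue of the series there. Its value at $\theta=0$ is as stated, because $L_1^\cB\psi(0)=\varpi(\cB)\psi(0)$.

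Use Lemma \ref{high}(1) for $|\operatorname{Im}s|\ge t_0$ and compactness for $|\operatorname{Im}s|\le t_0$. If $\mathcal U$ is small, then for $\theta\in\mathcal U$ the series continues to a fixed half plane $\operatorname{Re}s\ge1-\delta$, with uniform polynomial growth and only the pole $s(\theta)$, where $|s(\theta)-1|\le\delta/2$. For $\theta\notin\mathcal U$ the same holds with a smaller $\delta$ and no pole.

Now smooth the cutoff $q\le X$ over a length $X^{1-\delta_1}$, at a cost of $O(X^{2-\delta_1})$. Mellin inversion and a shift of the contour give the result if $\delta_1$ is small enough.
\end{proof}

\subsection{Dispersion over the denominators}
Fix $D$, a multiple $r_0$ of the integer in Lemma \ref{gap}, and $0<\epsilon<1/10$. Divide $(X,2X]$ into $\lceil X^\epsilon\rceil$ equal intervals. A \emph{cell} is the set of integers in one of these intervals and in one class modulo $r_0$.

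\begin{prop}\label{disp}
There is $\delta>0$ with the following property. Let
\[
\Psi(\gamma)=\langle\sigma(\gamma)v,v'\rangle\one_\cB(\gamma),
\]
where $\sigma$ is a representation of $\cG$ on $\C^D$ and $v,v'$ are unit vectors. Let $\nu$ be a complex function supported on a cell, with $\sum_m\nu(m)\varphi(m)=0$. Then
\[
S:=\sum_\gamma\nu(q(\gamma))\Psi(\gamma)\ll X^{1-\delta}\|\nu\|_1+X^{5/4+\epsilon}\|\nu\|_2 .
\]
The constants depend only on $D$, $r_0$ and $\epsilon$.
\end{prop}

\begin{proof}
We write $e(x)=e^{2\pi ix}$, and $A\lesssim B$ if $A\ll_{\epsilon'}X^{\epsilon'}B$ for all $\epsilon'>0$. The constants $c,C>0$ may change from line to line. Put
\[
\eta=\epsilon/4,\qquad Y=X^{1/4},\qquad Z=YX^\eta,\qquad n=\lfloor(\eta/8)\log X\rfloor .
\]

\textbf{\textit{Step 1: cutting the words.}}
Let $\mathcal S$ be the set of words with $q>Y$ all of whose proper suffixes have $q\le Y$, and let $\mathcal T=\cA^n\mathcal S$. The intervals $J(\gamma_2)$, $\gamma_2\in\mathcal T$, are disjoint and cover $(0,1)$ up to a null set. Each $\gamma_2\in\mathcal T$ consists of $n+1$ letters followed by a word with $q\le Y$. Hence $\sum_{\mathcal T}q(\gamma_2)^{-3/2}\ll7^nY^{1/2}$, and
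\[
\sum_{\gamma_2\in\mathcal T,\ q(\gamma_2)>Z}q(\gamma_2)^{-2}\ll7^n(Y/Z)^{1/2}\le X^{-\eta/4}.
\]
So the complement of the intervals $J(\gamma_2)$ with $q(\gamma_2)\le Z$ has measure $O(X^{-\eta/4})$ and $O(Z^2)$ components. For each $q\le2X$, it contains $O(X^{1-\eta/4})$ points $b/q$.

Take a smooth $\chi\ge0$, supported in $[1/2,2]$, with $\sum_{V\in2^\Z}\chi(\cdot/V)=1$ on $(0,\infty)$. By \eqref{prod},
\begin{equation}\label{cut}
S=\sum_{Y/2\le V\le2Z}S_V+O(X^{1-\eta/4}\|\nu\|_1),\qquad
S_V=\sum_{\gamma_1\in\cG}\sum_y\nu(x(\gamma_1)\cdot y)\langle\sigma(\gamma_1)\beta(y),v'\rangle .
\end{equation}
Here $V$ runs over powers of $2$, the vector $y=y(\gamma_2)$ runs over $\gamma_2\in\mathcal T$, and
\[
\beta(y)=\chi(q(\gamma_2)/V)\one_\cB(\gamma_2)\sigma(\gamma_2)v .
\]
Fix a smooth compactly supported $w\ge0$ on $\R^2$ with $w\ge1$ on $[0,4]^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
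|S_V|^2\ll\frac{X^2}{V^2}\,\mathcal V,\qquad
\mathcal V=\sum_{y,y'}\langle\beta(y),\beta(y')\rangle\sum_{x\ \rm primitive}w(Vx/X)\,\nu(x\cdot y)\overline{\nu(x\cdot y')}.
\end{equation}
Write $m=x\cdot y$, $m'=x\cdot y'$ and $\Delta=\det(y,y')$. We have $|\Delta|\le4V^2$.

\textbf{\textit{Step 2: small determinants.}}
If $\Delta=0$, then $y=y'$. For given $y$ and $m$ there are $O(X/V^2)$ vectors $x$. So these terms contribute $O(X\|\nu\|_2^2)$ to $\mathcal V$.

Let $0<\kappa<1$ be a parameter. Fix $m,m'$ in the cell, and count the triples $(x,y,y')$ with $0<|\Delta|\le2\kappa V^2$. There is a unique $g\in\SL_2(\Z)$ with bottom row $x$ such that $gy=(a,m)^{\mathsf T}$ with $0\le a<m$. Write $gy'=(a',m')^{\mathsf T}$, so that $\Delta=am'-a'm$. Then $\Delta$ is a multiple of $\gcd(m,m')$, and each multiple arises from $\gcd(m,m')$ pairs $(a,a')$. This leaves $O(\kappa V^2)$ pairs.

Given $a$, each row $(u,u')$ of $g^{-1}$ satisfies $|u|\ll X/V$ and $|ua+u'm|\ll V$. This region is a symmetric parallelogram of area $O(1)$, so it contains $O(1)$ primitive vectors. Hence there are $O(\kappa V^2)$ triples. In absolute value, these terms contribute $O(\kappa V^2\|\nu\|_1^2)$ to $\mathcal V$.

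\textbf{\textit{Step 3: separating the variables.}}
Let $\pi_r$ be the permutation representation of $\SL_2(\Z)$ on the primitive vectors of $(\Z/r\Z)^2$. In it, define
\[
\mathsf e_{m,y}=\sum_{j\in(\Z/r\Z)^\times}e(jm/r)\one_{\{jy\}},\qquad K_r(m,m';y,y')=\langle\mathsf e_{m,y},\mathsf e_{m',y'}\rangle .
\]
Then $K_r=0$ unless $r\mid\Delta$. If $y,y'$ are primitive and $jy\equiv j'y'\bmod M$, then $\gcd(j,M)=\gcd(j',M)$. So orthogonality of characters gives
\begin{equation}\label{dens}
\sum_{r\mid M}K_r(m,m';y,y')=\#\{x\bmod M:\ x\cdot y\equiv m,\ x\cdot y'\equiv m'\}.
\end{equation}

For $\Delta\ne0$, let
\[
x=\Delta^{-1}(my_2'-m'y_2,\ m'y_1-my_1')
\]
be the real solution of $x\cdot y=m$, $x\cdot y'=m'$. The matrix $(y,y')$ has Smith form $\operatorname{diag}(1,|\Delta|)$. So for $M=|\Delta|$, the count in \eqref{dens} is $|\Delta|$ if $x\in\Z^2$ and $0$ otherwise. By M\"obius inversion, the indicator that $x$ is a primitive integer vector is
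\[
\frac1{|\Delta|}\sum_{k\mid\gcd(m,m')}\mu(k)\sum_{r\le4V^2}K_r(m/k,m'/k;y,y').
\]

Let $\chi_1:\R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. On the range of summation,
\[
w(Vx/X)\,\chi_1\Big(\frac{\Delta}{\kappa V^2}\Big)\frac{V^2}{|\Delta|}=\Omega\Big(\frac mX,\frac{m'}X,\frac yV,\frac{y'}V\Big),
\]
where $\Omega$ is smooth on $\R^6$ and has fixed compact support. It vanishes when $\Delta=0$, and each of its derivatives is bounded by a power of $1/\kappa$. Thus $\int|\widehat\Omega(u)|(1+|u|)^Bdu\ll_B\kappa^{-O_B(1)}$ for every $B$.

For $u=(u_1,u_2,u_3,u_4)\in\R\times\R\times\R^2\times\R^2$, put
\[
\nu_k(m)=\nu(km)e(u_1km/X),\qquad
\Xi_{k,r}=\sum_ye(u_3\cdot y/V)\,\beta(y)\otimes\sum_m\nu_k(m)\mathsf e_{m,y}.
\]
Define $\Xi'_{k,r}$ in the same way, with $-u_2,-u_4$ in place of $u_1,u_3$. Fourier inversion and Step 2 give
\begin{equation}\label{sep}
\mathcal V=\frac1{V^2}\int\widehat\Omega(u)\,\Sigma(u)\,du+O\big(X\|\nu\|_2^2+\kappa V^2\|\nu\|_1^2\big),\qquad
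\Sigma(u)=\sum_k\mu(k)\sum_{r\le4V^2}\langle\Xi_{k,r},\Xi'_{k,r}\rangle .
\end{equation}

Let $P$ be the orthogonal projection onto the $\Gamma(r_0)$-invariant vectors of $\pi_r$, and let $P^\perp=1-P$. Both commute with $\pi_r$. We split the inner sum of $\Sigma(u)$ as
\begin{equation}\label{split}
\sum_{Y^2<r\le4V^2}\langle\Xi,\Xi'\rangle+\sum_{r\le Y^2}\langle P^\perp\Xi,P^\perp\Xi'\rangle+\sum_{r\le Y^2}\langle P\Xi,P\Xi'\rangle .
\end{equation}
Steps 4--6 treat these three sums. Every bound for $\Xi$ also holds for $\Xi'$.

\textbf{\textit{Step 4: large moduli.}}
Put $\rho=\sigma\otimes\pi_r$ and
\[
\mathsf v=v\otimes\sum_m\nu_k(m)\mathsf e_{m,(0,1)^{\mathsf T}},\qquad
E_{k,r}=\|\mathsf v\|^2=\sum_{j\in(\Z/r\Z)^\times}\Big|\sum_m\nu_k(m)e(jm/r)\Big|^2 .
\]
With $\omega(z)=\chi(z_2)e(u_3\cdot z)$, we have
\[
\Xi_{k,r}=\sum_{\gamma_2\in\mathcal T}\one_\cB(\gamma_2)\,\omega(y(\gamma_2)/V)\,\rho(\gamma_2)\mathsf v .
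\]
The vectors $\rho(\gamma)\mathsf v$ and $\rho(\tilde\gamma)\mathsf v$ are orthogonal unless $r$ divides $\det(y(\gamma),y(\tilde\gamma))$. Among words with $q\asymp Q$, each value of this determinant occurs for $O(Q^2)$ pairs, since it leaves $O(1)$ choices of $\tilde\gamma$ for each $\gamma$. Therefore
\begin{equation}\label{triv}
\Big\|\sum_{q(\gamma)\asymp Q}c_\gamma\,\rho(\gamma)\mathsf v\Big\|^2\ll\frac{Q^4E_{k,r}}r\qquad\text{if }|c_\gamma|\le1\text{ and }r\ll Q^2 .
\end{equation}
The large sieve inequality \cite[Chapter 7]{IwK} gives $\sum_{r\le Q}E_{k,r}\ll(X+Q^2)\|\nu_k\|_2^2$. The divisor bound gives $\sum_k\|\nu_k\|_2^2\lesssim\|\nu\|_2^2$. Hence
\begin{equation}\label{large}
\sum_k\sum_{Y^2<r\le4V^2}\|\Xi_{k,r}\|^2\lesssim\frac{V^4}{Y^2}(X+V^4)\|\nu\|_2^2\ll V^4X^{1/2+4\eta}\|\nu\|_2^2 .
\end{equation}

\textbf{\textit{Step 5: the free block.}}
Let $r\le Y^2$, and let $\rho^\perp$ be the restriction of $\rho$ to the range of $P^\perp$. Writing $\gamma_2=\gamma_0\gamma_3$, we get
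\[
P^\perp\Xi_{k,r}=\sum_{\gamma_3\in\mathcal S}\one_\cB(\gamma_3)\,\mathsf M(y(\gamma_3))\,P^\perp\rho(\gamma_3)\mathsf v,\qquad
\mathsf M(y)=\sum_{\gamma_0\in\cA^n}\omega(\gamma_0y/V)\rho^\perp(\gamma_0).
\]
Mellin inversion in the variable $\lambda>0$ gives, for $z\in[0,1]$,
\[
\omega(\lambda z,\lambda)=\int_\R\Phi_t(z)\lambda^{-2(1+it)}dt,\qquad\|\Phi_t\|\ll_j(1+|u|)^{j+1}(1+|t|)^{-j}.
\]
If $y=y_2(z,1)^{\mathsf T}$, then $\gamma_0y=y_2\gamma_0'(z)^{-1/2}(\gamma_0z,1)^{\mathsf T}$. So for every vector $v_0$,
\[
\mathsf M(y)^*v_0=\int_\R(V/y_2)^{2(1-it)}\,L^n_{1-it,\rho^\perp}\big(\overline{\Phi_t}\,v_0\big)(z)\,dt .
\]
The representation $\rho^\perp$ is an orthogonal sum of representations $\sigma\otimes\pi$ as in Lemma \ref{gap}, and $\mathsf M(y)$ preserves each summand. Hence
\begin{equation}\label{M}
\|\mathsf M(y)\|\ll(1+|u|)^C(V/y_2)^2e^{-cn}.
\end{equation}

Split $\mathcal S$ into $O(\log X)$ ranges $Q<q(\gamma_3)\le2Q$ with $Y\le Q\le2V$. Cover the vectors $y(\gamma_3)$ in one range by $O(\kappa_1^{-2})$ disjoint squares of side $\kappa_1Q$, where $\kappa_1=e^{-cn/3}$ with $c$ as in \eqref{M}. In each square, replace $\mathsf M(y(\gamma_3))$ by its value at one chosen vector of that range and square.

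This changes the coefficient of $\rho(\gamma_0\gamma_3)$ by $O(\kappa_1(1+|u|))$, and only for words with $q(\gamma_0\gamma_3)\asymp V$. By \eqref{triv} at scale $V$, the total error for the range is $O(\kappa_1(1+|u|)V^2(E_{k,r}/r)^{1/2})$.

After the replacement, use \eqref{M} and then \eqref{triv} at scale $Q$, which is allowed since $r\le Y^2\le Q^2$. Each square contributes $O((1+|u|)^Ce^{-cn}V^2(E_{k,r}/r)^{1/2})$. As $n\asymp\log X$, we obtain
\[
\|P^\perp\Xi_{k,r}\|^2\ll(1+|u|)^CX^{-c}\,V^4E_{k,r}/r .
\]
Finally, $E_{k,r}/r\le\sum_{m\equiv m'\bmod r}|\nu_k(m)\nu_k(m')|$. Separating the terms $m=m'$ and using the divisor bound gives
\begin{equation}\label{new}
\sum_k\sum_{r\le Y^2}\|P^\perp\Xi_{k,r}\|^2\lesssim(1+|u|)^CX^{-c}\,V^4\big(\|\nu\|_1^2+X^{1/2}\|\nu\|_2^2\big).
\end{equation}

\textbf{\textit{Step 6: the invariant part.}}
Put $r_1=\gcd(r,r_0)$. The $\Gamma(r_0)$-orbits on primitive vectors modulo $r$ are the classes modulo $r_1$, and each has $\gg r^2$ elements. Consider the sum of $e(jm/r)$ over the units $j$ in one class modulo $r_1$. Up to phases, it is an average of the Ramanujan sums $c_r(m+lr/r_1)$ over $l\bmod r_1$. Each of these is at most $r_1\gcd(m,r)$ in absolute value. Therefore
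\[
\|P\mathsf e_{m,y}\|\ll\gcd(m,r)/r .
\]
Let $\tau$ be the divisor function. We have $\sum_{m\le2X}\gcd(m,r)\le2X\tau(r)$, and $\sum_{r>Y^2}\tau(r)\gcd(m,r)r^{-2}\lesssim Y^{-2}$ for $m\le2X$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{tail}
\sum_k\sum_{r>Y^2}\|P\Xi_{k,r}\|^2\ll V^4\sum_k\sum_{r>Y^2}\frac{X\tau(r)}{r^2}\sum_m|\nu_k(m)|^2\gcd(m,r)\lesssim V^4X^{1/2}\|\nu\|_2^2 .
\end{equation}
So we may extend the third sum of \eqref{split} to all $r$. The extended sum has the absolutely convergent kernel
\[
\mathfrak S=\sum_{k\mid\gcd(m,m')}\mu(k)\sum_{r\ge1}\langle P\mathsf e_{m/k,y},P\mathsf e_{m'/k,y'}\rangle .
\]

To evaluate it, restrict to $r\mid M/k$, where $M$ tends to infinity through factorials. Let $\tilde y,\tilde y'$ be independent and uniform among the primitive vectors modulo $M$ that are congruent to $y,y'$ modulo $r_0$. The inner product above is the expectation of $K_r(m/k,m'/k;\tilde y,\tilde y')$. By \eqref{dens} and M\"obius inversion, the restricted sum equals
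\[
\sum_{x\ {\rm primitive}\bmod M}\operatorname{Prob}(x\cdot\tilde y\equiv m\bmod M)\,\operatorname{Prob}(x\cdot\tilde y'\equiv m'\bmod M).
\]
Put $\varphi_0(m)=\prod_{l\mid m,\ l\nmid r_0}(1-1/l)$, where $l$ runs over primes. After a change of basis taking $x$ to $(0,1)$, a count at each prime gives
\[
\operatorname{Prob}(x\cdot\tilde y\equiv m\bmod M)=\one_{x\cdot y\equiv m\bmod r_0}\ \frac{r_0}M\,\varphi_0(m)\prod_{l\mid M,\ l\nmid r_0}(1-l^{-2})^{-1}.
\]
Thus $\mathfrak S=\varphi_0(m)\varphi_0(m')\mathfrak S_0$, where $\mathfrak S_0=O(1)$ depends only on $m,m',y,y'$ modulo $r_0$.

On a cell, $m\bmod r_0$ is fixed, and $\varphi_0(m)$ is a constant multiple of $\varphi(m)/m$. The function $e(u_1m/X)X/m$ varies there by $O((1+|u|)X^{-\epsilon})$. So the hypothesis on $\nu$ gives
\[
\sum_m\nu(m)e(u_1m/X)\varphi_0(m)\ll(1+|u|)X^{-\epsilon}\|\nu\|_1,
\]
and likewise for $m'$. Summing trivially over $y$ and $y'$,
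\begin{equation}\label{old}
\sum_k\mu(k)\sum_{r\ge1}\langle P\Xi_{k,r},P\Xi'_{k,r}\rangle\ll(1+|u|)^2X^{-2\epsilon}V^4\|\nu\|_1^2 .
\end{equation}

\textbf{\textit{Step 7: conclusion.}}
By \eqref{split}, \eqref{large}, \eqref{new}, \eqref{tail} and \eqref{old},
\[
|\Sigma(u)|\lesssim(1+|u|)^CV^4\big(X^{-c}\|\nu\|_1^2+X^{1/2+4\eta}\|\nu\|_2^2\big),
\]
with $c$ and $C$ independent of $\kappa$. Since $4\eta=\epsilon$, \eqref{CS} and \eqref{sep} give
\[
|S_V|^2\lesssim(\kappa+\kappa^{-C}X^{-c})X^2\|\nu\|_1^2+\kappa^{-C}X^{5/2+\epsilon}\|\nu\|_2^2 .
\]
Choose $\kappa$ so that $\kappa^{-C}=X^{\min(c,\epsilon)/2}$, and sum over $V$ in \eqref{cut}.
\end{proof}

\subsection{Fourier inversion}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Psi_\theta=e^{i\langle\theta,W\rangle}\one_{\cG(g,\cB)}$. By \eqref{sigma} at level $N$, it has the form required in Proposition \ref{disp}, with $D=|G_N|$. Choose $r_0$ there to be a multiple of $N$. Apply Proposition \ref{avg} with $r=r_0$, and let $\epsilon\le\delta_1/2$ be small.

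For a cell $\mathcal C$, put
\[
\mathsf a_{\mathcal C}(\theta)=\sum_{m\in\mathcal C}\varphi(m)\EE_m\Psi_\theta\Big/\sum_{m\in\mathcal C}\varphi(m).
\]
Let $q\in\mathcal C$. Let $v_0$ be the indicator of the elements of $G_{r_0}$ with lower right entry $q$, and let $v_1$ be the indicator of those among them that reduce to $g$. Then $\bar v_1/\bar v_0=\omega_q(g)$. Applying Proposition \ref{avg} to the numerator and the denominator gives
\[
\mathsf a_{\mathcal C}(\theta)=\mathsf m_q(\theta)+O(X^{-\epsilon}),\qquad\mathsf m_q(\theta)=\one_{\mathcal U}(\theta)\,C_q(\theta)\,q^{2s(\theta)-2},
\]
where $C_q(\theta)=\varrho(\theta,v_1,\cB)/\varrho(0,v_0,\cA)$. The function $C_q$ is continuous, depends only on $q\bmod r_0$, and satisfies $C_q(0)=\mathsf c_q$.

Let $\cQ\subset\mathcal C$. Let $\nu_0$ vanish off $\cQ$ and have modulus $1$ on $\cQ$, with $\nu_0(q)(\EE_q\Psi_\theta-\mathsf a_{\mathcal C}(\theta))\ge0$. Subtract a multiple of $\one_{\mathcal C}$ from $\nu_0$ to get a function $\nu$ with $\sum\nu\varphi=0$. Since $\varphi(m)\gg X/\log X$, we have $\|\nu\|_1\ll|\cQ|\log X$ and $\|\nu\|_2\ll|\cQ|^{1/2}\log X$. For this $\nu$, the sum in Proposition \ref{disp} is
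\[
S=\sum_{q\in\cQ}\varphi(q)\,|\EE_q\Psi_\theta-\mathsf a_{\mathcal C}(\theta)|.
\]
Summing over the $O(X^\epsilon)$ cells, we find $0<\delta\le\epsilon$ such that
\begin{equation}\label{key}
\sum_{q\in\cQ}|\EE_q\Psi_\theta-\mathsf m_q(\theta)|\ll X^{-\delta}|\cQ|+X^{1/4+2\epsilon}|\cQ|^{1/2}
\end{equation}
for every set $\cQ$ of integers in $(X,2X]$, uniformly in $\theta\in\Theta$.

\textbf{\textit{Part 1.}}
Fix $\theta$, and let $\cQ$ be the set of $q$ for which the summand in \eqref{key} exceeds $X^{-\delta/2}$. Then \eqref{key} gives $|\cQ|\ll X^{1/2+5\epsilon}$. We have $\mathsf m_q(0)=\mathsf c_q$, and $\mathsf m_q(\theta)$ decays like a power of $q$ for each fixed $\theta\ne0$. Apply this to representatives in $\Theta$ of the finitely many characters of $\Lambda/\Lambda'$, and sum over dyadic $X$. Orthogonality of characters proves (1).

\textbf{\textit{Part 2.}}
Let $\mathcal E$ be the set of $q$ such that
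\[
\int_\Theta|\EE_q\Psi_\theta-\mathsf m_q(\theta)|\,d\theta>(\log q)^{-d-1}.
\]
Integrating \eqref{key} over $\Theta$ with $\cQ=\mathcal E\cap(X,2X]$ shows that $\mathcal E$ is sparse. Let $q=e^t\notin\mathcal E$ and $\xi\in\Lambda_g$. Apply Fourier inversion on $\Lambda$, and substitute $\theta=B_t^{-1}u$. Since $\det B_t=t^{p+h/2}$, the left side of the formula in (2) equals
\begin{equation}\label{inv}
\frac{\covol(\Lambda)}{(2\pi)^d}\int_{B_t\mathcal U}C_q(B_t^{-1}u)\,\mathsf h_t(u)\,e^{-i\langle u,B_t^{-1}(\xi-A_t)\rangle}du+o(1),
\end{equation}
where
\[
\mathsf h_t(u)=\exp\big(2t(s(B_t^{-1}u)-1)-i\langle B_t^{-1}u,A_t\rangle\big).
\]

Use Proposition \ref{avg} with $v=1$ and $\cB=\cA$. It shows that the random variable in (H2) has characteristic function $\mathsf h_t(u)+o(1)$, locally uniformly in $u$. Hence $\mathsf h_t$ converges locally uniformly to the characteristic function $\widehat{\mathsf F}$ of the limit law.

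That law has a density, so $|\widehat{\mathsf F}|<1$ on the unit sphere. Thus $t\operatorname{Re}(1-s(B_t^{-1}u))\gg1$ for $|u|=1$ and all large $t$. Given a small $\theta=(\theta_p,\theta_h)\ne0$, choose $t$ with $|B_t\theta|=1$. Then $1/t\ge\max(|\theta_p|,|\theta_h|^2)$, and so
\[
\operatorname{Re}(1-s(\theta))\gg|\theta_p|+|\theta_h|^2 .
\]
By compactness this holds on all of $\mathcal U$. It follows that $|\mathsf h_t(u)|\le e^{-c(|u_p|+|u_h|^2)}$ on $B_t\mathcal U$.

By dominated convergence, the function $\one_{B_t\mathcal U}(u)\,C_q(B_t^{-1}u)\mathsf h_t(u)-\mathsf c_q\widehat{\mathsf F}(u)$ tends to $0$ in $L^1(\R^d)$. Therefore \eqref{inv} equals $\mathsf c_q\covol(\Lambda)\,\mathsf F(B_t^{-1}(\xi-A_t))+o(1)$, uniformly in $\xi$.
\end{proof}

\begin{thebibliography}{MOW}

\bibitem[AD]{AD} J. Aaronson and M. Denker, \emph{Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps}, Stoch. Dyn. 1 (2001).

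\bibitem[ABH]{ABH} C. Aistleitner, B. Borda and M. Hauke, \emph{On the distribution of partial quotients of reduced fractions with fixed denominator}, arXiv:2210.14095.

\bibitem[BV]{BV} V. Baladi and B. Vall\'ee, \emph{Euclidean algorithms are Gaussian}, J. Number Theory 110 (2005).

\bibitem[BD]{BD} S. Bettin and S. Drappeau, \emph{Limit laws for rational continued fractions and value distribution of quantum modular forms}, Proc. Lond. Math. Soc. 125 (2022).

\bibitem[B+]{B+} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel, D. Mili\'cevi\'c and W. Sawin, \emph{The second moment theory of families of $L$-functions}, Mem. Amer. Math. Soc. 282 (2023).

\bibitem[BGS]{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Generalization of Selberg's $3/16$ theorem and affine sieve}, Acta Math. 207 (2011).

\bibitem[BK]{BK} J. Bourgain and A. Kontorovich, \emph{On Zaremba's conjecture}, Ann. of Math. 180 (2014).

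\bibitem[CN]{CN} P. Constantinescu and A. Nordentoft, \emph{Residual equidistribution of modular symbols and cohomology classes for quotients of hyperbolic $n$-space}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[Do]{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).

\bibitem[GH]{GH} Y. Guivarc'h and J. Hardy, \emph{Th\'eor\`emes limites pour une classe de cha\^ines de Markov et applications aux diff\'eomorphismes d'Anosov}, Ann. Inst. H. Poincar\'e Probab. Statist. 24 (1988).

\bibitem[Hen]{Hen} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem[He]{He} D. Hensley, \emph{The number of steps in the Euclidean algorithm}, J. Number Theory 49 (1994).

\bibitem[Hi]{Hi} D. Hickerson, \emph{Continued fractions and density results for Dedekind sums}, J. Reine Angew. Math. 290 (1977).

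\bibitem[IK]{IK} M. Iosifescu and C. Kraaikamp, \emph{Metrical theory of continued fractions}, Kluwer, 2002.

\bibitem[IwK]{IwK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[LS]{LS} F. Ledrappier and O. Sarig, \emph{Fluctuations of ergodic sums for horocycle flows on $\Z^d$-covers of finite volume surfaces}, Discrete Contin. Dyn. Syst. 22 (2008).

\bibitem[LeS]{LeS} J. Lee and H.-S. Sun, \emph{Dynamics of continued fractions and distribution of modular symbols}, arXiv:1902.06277.

\bibitem[Lu]{Lu} A. Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Birkh\"auser, 1994.

\bibitem[MOW]{MOW} M. Magee, H. Oh and D. Winter, \emph{Uniform congruence counting for Schottky semigroups in $\SL_2(\Z)$}, J. Reine Angew. Math. 753 (2019).

\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Arithmetic conjectures suggested by the statistical behavior of modular symbols}, arXiv:1910.12798.

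\bibitem[OP]{OP} H. Oh and W. Pan, \emph{Local mixing and invariant measures for horospherical subgroups on abelian covers}, Int. Math. Res. Not. (2019), 6036--6088.

\bibitem[OW]{OW} H. Oh and D. Winter, \emph{Uniform exponential mixing and resonance free regions for convex cocompact congruence subgroups of $\SL_2(\Z)$}, J. Amer. Math. Soc. 29 (2016).

\bibitem[Pa]{Pa} W. Pan, \emph{Local mixing on abelian covers of hyperbolic surfaces with cusps}, arXiv preprint, 2017.

\bibitem[PR]{PR} Y. Petridis and M. Risager, \emph{Arithmetic statistics of modular symbols}, Invent. Math. 212 (2018).

\bibitem[RG]{RG} H. Rademacher and E. Grosswald, \emph{Dedekind sums}, Math. Assoc. America, 1972.

\bibitem[RS]{RS} J. Rickards and K. Stange, \emph{Reciprocity obstructions in semigroup orbits in $\SL(2,\Z)$}, Duke Math. J. 174 (2025).

\bibitem[Se]{Se} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).

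\bibitem[Sh]{Sh} I. Shkredov, \emph{On some results of Korobov and Larcher and Zaremba's conjecture}, arXiv:2603.14116.

\bibitem[Sq]{Sq} \emph{Modular symbols in arithmetic progressions and the squarefree case}, arXiv:2612.15022.

\bibitem[Va]{Va} I. Vardi, \emph{Dedekind sums have a limiting distribution}, Int. Math. Res. Not. (1993).

\bibitem[Wo]{Wo} K. Wohlfahrt, \emph{An extension of F. Klein's level concept}, Illinois J. Math. 8 (1964).

\bibitem[Zh]{Zh} X. Zhang, \emph{Expansion in $\SL_2(\Z/q\Z)$ and Zaremba's conjecture}, arXiv:2605.02518.

\end{thebibliography}

\end{document}
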